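\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\def\F{\mathbb{F}}
\def\bG{\mathbf{G}}
\def\bM{\mathbf{M}}
\def\bH{\mathbf{H}}
\def\tG{\widetilde{\mathbf{G}}}
\def\Alt{\mathfrak{A}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\PSL{{\rm PSL}}
\def\PGL{{\rm PGL}}

\title{The strengthened Brou\'e abelian defect group conjecture for the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
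\maketitle

\begin{abstract}
We prove that, over any complete discrete valuation ring, a $2$-block of a finite group with abelian defect groups is splendidly Rickard equivalent to its Brauer correspondent. Thus Brou\'e's conjecture and its strengthening by Kessar and Linckelmann hold for $p=2$. For odd $p$ we prove the same for groups whose non-abelian composition factors of order divisible by $p$ have the form $\PSL(2,q)$. Both results follow from a reduction theorem that is valid at every prime.
\end{abstract}

\section{Introduction}

We fix a prime $p$ and an algebraic closure $k$ of $\F_p$. Brou\'e's conjecture \cite{Br} predicts that, over a large enough coefficient ring, a block with abelian defect groups is derived equivalent to its Brauer correspondent. Kessar and Linckelmann \cite[page 186]{KL} strengthened it by asking for a splendid Rickard equivalence with no hypothesis on the residue field. Huang, Li and Zhang \cite{HLZ} proved the strengthened conjecture for the $p$-blocks of $\SL(2,p^n)$ and $\GL(2,p^n)$. We extend their theorem to all finite groups when $p=2$, and to all groups built from the groups $\PSL(2,q)$ when $p$ is odd.

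Let $\O$ be a complete discrete valuation ring with residue field of characteristic $p$, or a field of characteristic $p$. Modules are finitely generated and complexes are bounded. We write $\simeq$ for homotopy equivalence and $X^*$ for the dual of $X$. A complex is {\it minimal} if it has no non-zero contractible summand. An $(\O G,\O H)$-bimodule is viewed as an $\O(G\times H)$-module, and $\Delta U=\{(u,u)\mid u\in U\}$.

A {\it Rickard complex} for symmetric algebras $A$ and $B$ is a complex $X$ of $(A,B)$-bimodules, projective on each side, with $X\otimes_BX^*\simeq A$ and $X^*\otimes_AX\simeq B$. For block algebras, we call $X$ a {\it permutation Rickard complex} if its terms are $p$-permutation modules. It is {\it splendid} if its terms are moreover relatively $\Delta P$-projective, where $P$ is a common defect group.

Our main results are as follows.

\begin{theorem}\label{main}
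Let $p=2$, let $G$ be a finite group, and let $b$ be a block of $\O G$ with an abelian defect group $P$. Let $c$ be its Brauer correspondent. Then $\O Gb$ and $\O N_G(P)c$ are splendidly Rickard equivalent.
\end{theorem}

\begin{theorem}\label{mainodd}
The same holds for every prime $p$, provided that each non-abelian composition factor of $G$ of order divisible by $p$ is isomorphic to $\PSL(2,q)$ for some prime power $q$.
\end{theorem}

Here $q$ may vary with the factor and need not be a power of $p$. So Theorem \ref{mainodd} contains \cite[Theorem 1.1]{HLZ}, its analogue in non-defining characteristic, and the strengthened conjecture for all $p$-solvable groups.

Both theorems are deduced from a statement over $k$. The group $\A(G):=\Aut(G)\times\Aut(k)$ acts on the ring $kG$, and we denote stabilisers by subscripts. For a block $b$ of $kG$ with abelian defect groups, we always write $(P,e)$ for a maximal $b$-Brauer pair and put
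$$C:=C_G(P),\qquad H:=N_G(P,e),\qquad E:=H/C .$$
A complex $X$ of $(kGb,kHe)$-bimodules is {\it invariant} if ${}^\tau X\simeq X$ for all $\tau\in\A(G)_{(P,e)}$. We call $b$ {\it good} if there is an invariant permutation Rickard complex for $kGb$ and $kHe$. Good blocks satisfy the strengthened conjecture (Proposition \ref{descent}). Consider the following condition on a non-abelian simple group $T$.

\medskip
\noindent{\bf (I)} {\it Let $G=LP$, where $L$ is a normal quasi-simple subgroup with $L/Z(L)\cong T$ and $P$ is an abelian defect group of a block $b$ of $kG$. Then there is an invariant permutation Rickard complex for $kGb$ and $kHe$ that is induced from $\{(g,h)\in G\times H\mid gL=hL\}$.}

\begin{theorem}\label{reduction}
Let $G$ be a finite group. Suppose that every non-abelian simple section of $G$ of order divisible by $p$ satisfies {\rm (I)}. Then every block of $kG$ with abelian defect groups is good.
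\end{theorem}

Theorem \ref{reduction} is proved in Section \ref{s:red}. We verify (I) for $\PSL(2,q)$ in Section \ref{s:psl}, and for all simple groups at $p=2$ in Sections \ref{s:lie} and \ref{s:two}. The proofs use the classification of finite simple groups. We do not verify (I) in general for odd $p$, where the conjecture remains open.

The strengthened conjecture was known for cyclic blocks \cite{KL}, for Klein four defect groups and alternating groups \cite{Hu}, and for certain $p$-solvable groups \cite{Mil}, among other cases. As far as we know, Brou\'e's original conjecture was open for $p=2$. It had been proved for principal $2$-blocks (see \cite{Mar}, \cite{CR}), for defect groups of rank at most $4$ \cite{EL} or without a direct factor of order $2$ \cite{ZZ}, for Klein four hyperfocal subgroups \cite{HZZ}, and for inertial quotients of prime order \cite{ZhZ}.

For principal blocks there are reduction theorems of Marcus \cite{Mar} and Zhou \cite{Zh}. The idea of requiring a complex to be stable rather than extendible is Zhou's. Our analysis of a minimal counterexample follows the one made for inertial blocks in \cite{ZZ} and \cite{JZZ}. At the level of simple groups we rely on the equivalences of Okuyama and Yoshii as presented in \cite{HLZ}, on \cite{BDR}, \cite{CR} and \cite{KMN}, and on the work of Eaton, Kessar, K\"ulshammer and Sambale \cite{EKKS}. Standard block theory is used as in \cite{Lin}.

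\section{Invariant complexes and coefficient rings}

\subsection{Normalised complexes}

Let $X$ be a complex of $p$-permutation $(kG,kG')$-bimodules that are projective on each side. The vertices of its terms have the form $\Delta\psi=\{(\psi(u),u)\mid u\in U\}$, with $U\le G'$ and $\psi:U\to G$ injective. We write $X(\psi)$ for the Brauer construction at $\Delta\psi$. Let $Y$ be a complex of the same kind for $G'$ and $G''$, and let $\rho:U\to G$ be injective, where $U$ is a $p$-subgroup of $G''$. Then the natural maps give an isomorphism
\begin{equation}\label{brauer}
(X\otimes_{kG'}Y)(\rho)\cong\bigoplus_\beta X(\rho\beta^{-1})\otimes_{kC_{G'}(\beta U)}Y(\beta),
\end{equation}
where $\beta$ runs over the $G'$-conjugacy classes of injective homomorphisms $U\to G'$; see \cite[\S4]{Ric} and \cite[\S7]{BP}.

A permutation Rickard complex $X$ for $kGb$ and $kHe$ is {\it normalised} if the homology of $eX(\Delta P)$ is concentrated in degree $0$ and is isomorphic to $kCe$ as a module for $(C\times C)\Delta H$. The local analysis in the next proof is modelled on that of $p$-permutation equivalences in \cite{BP}.

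\begin{proposition}\label{normalise}
Let $b$ and $b'$ be blocks of $kG$ and $kG'$ with abelian defect groups, with local data $P,e,C,H$ and $P',e',C',H'$. Let $X$ be a permutation Rickard complex for $kGb$ and $kH'e'$.

\noindent{\rm(1)} There is a shift $M$ of a $p$-permutation Morita bimodule for $kH'e'$ and $kHe$ such that $X\otimes_{kH'}M$ is normalised. It is unique up to isomorphism.

\noindent{\rm(2)} Suppose that $(H',e')=(H,e)$ and that $X$ is normalised. If $X$ is minimal, then it is splendid. If $Z\le P\cap Z(G)$, then $X(\Delta Z)$ is again a normalised permutation Rickard complex for $kGb$ and $kHe$.
\end{proposition}

\begin{proof}
We have $X(\psi)=0$ unless the domain $U$ of $\psi$ lies in $P'$. Fix $U\le P'$. Consider pairs $(\psi,f)$ with $\psi:U\to G$ injective and $f$ a block of $kC_G(\psi U)$. Call such a pair {\it active} if $Y=fX(\psi)$ is not acyclic.

By \eqref{brauer} applied to $X^*\otimes_{kG}X$, the indecomposable bimodule $kC_{H'}(U)e'$ is homotopy equivalent to the sum of the complexes $Y^*\otimes_{kC_G(\psi U)}Y$ over the $G$-classes of pairs. Such a summand is the endomorphism complex of $Y$, so it is acyclic only if $Y$ is. This gives:

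(a) {\it The active pairs form one $G$-class. For $Y_0=f_0X(\psi_0)$ with $(\psi_0,f_0)$ active, we have $Y_0^*\otimes Y_0\simeq kC_{H'}(U)e'$.}

If $(\psi,f)$ is not active, then $Y\otimes_{kC_{H'}(U)}Y_0^*$ is an acyclic summand of $(X\otimes X^*)(\psi\psi_0^{-1})$. The latter complex is homotopy equivalent to a module, so this summand is contractible. Tensoring with $Y_0$ gives:

(b) {\it If $(\psi,f)$ is not active, then $fX(\psi)$ is a contractible complex of bimodules.}

(1). An active pair for $U=P'$ yields a $b$-Brauer pair $(\psi P',f)$, so $|P'|\le|P|$. Applying \eqref{brauer} to $X\otimes X^*$ at $\Delta P$ gives $|P|\le|P'|$. By (a), the isomorphisms $\psi:P'\to P$ with $(\psi,e)$ active form one $H$-orbit. The same argument for $e(X\otimes X^*)(\Delta P)e\simeq kCe$ shows that they form one $H'$-orbit. It also shows that, for such a $\psi$, the complex $Y=eX(\psi)$ is a Rickard complex for $kCe$ and $kC'e'$. Thus $\psi$ induces an isomorphism $H'/C'\cong H/C$, and $N:=N_{H\times H'}(\Delta\psi)$ is the corresponding fibre product.

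The algebras $kCe$ and $kC'e'$ have one simple module each. Hence the homology of $Y$ lies in one degree and is a Morita bimodule $W$. The terms of $Y$ are projective $k(N/\Delta\psi)$-modules, so $Y$ splits and $W$ is projective for $N/\Delta\psi$ as well. By \cite[Theorem 3.4]{Mar}, $M_1=\Ind_N^{H\times H'}W$ is a Morita bimodule for $kHe$ and $kH'e'$. It is a $p$-permutation module with $M_1(\psi)=W$. Since $W\otimes_{kC'}W^*\cong kCe$ equivariantly, \eqref{brauer} shows that a shift of $M_1^*$ has the required property.

For uniqueness, suppose that $H'=H$ and that $X$ and $X\otimes M$ are both normalised. By (a) and \eqref{brauer}, $M$ lies in degree $0$ and $M(\Delta P)\cong kCe$ as a module for $N_{H\times H}(\Delta P)$. An indecomposable $p$-permutation module is determined by its Brauer construction at a vertex. Hence $M\cong kHe$.

(2). For $U\le P$ the complex $X(\Delta U)$ is not contractible, because its Brauer construction at $\Delta P$ is not. By (a) and (b), every active $\psi$ is therefore $G$-conjugate to an inclusion.

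Let $X$ be minimal, and let $\Delta\psi$ be maximal among the vertices of the summands of its terms. Then $X(\psi)$ is a non-zero minimal complex of projective modules for $N_{G\times H}(\Delta\psi)/\Delta\psi$. It is thus not acyclic, and $\Delta\psi$ is conjugate to a subgroup of $\Delta P$.

Finally, (a) gives $X(\Delta Z)^*\otimes X(\Delta Z)\simeq kHe$. The complex $X(\Delta Z)\otimes X(\Delta Z)^*$ is a non-acyclic summand of $(X\otimes X^*)(\Delta Z)\simeq kGb$, so it is homotopy equivalent to $kGb$.
\end{proof}

\subsection{Graded complexes}\label{graded}

Suppose that $G$ and $G'$ map onto the same group, with kernels $N$ and $N'$, and let $\Omega\le G\times G'$ be the fibre product. A complex is {\it graded} if it has the form $\Ind_\Omega^{G\times G'}X^1$. Duals and tensor products of graded complexes are graded.

Let $c$ and $c'$ be central idempotents of $kG$ and $kG'$ that lie in $kN$ and $kN'$. Suppose that $X^1=cX^1c'$ has terms projective on each side. Then $\Ind X^1$ is a Rickard complex for $kGc$ and $kG'c'$ if and only if the action maps
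\begin{equation}\label{action}
kNc\to\End^\bullet_{(kN')^{\rm op}}(X^1),\qquad (kN'c')^{\rm op}\to\End^\bullet_{kN}(X^1)
\end{equation}
are homotopy equivalences over $(N\times N)\Delta G$ and $(N'\times N')\Delta G'$ respectively. Indeed, the action maps of $\Ind X^1$ are induced from these (cf.\ \cite{Mar}).

Suppose now that the common quotient is an abelian $p$-group onto which the defect groups map. Then $\Omega$ is normal of $p$-power index. Green's indecomposability theorem, which applies equally to complexes, shows that summands of graded complexes are graded. If $X$ is graded in Proposition \ref{normalise} (1), then $X(\psi)\ne0$ forces $\Delta\psi\le\Omega$. So $M$ and $X\otimes M$ are graded too.

\subsection{Transfer and descent}

A complex $X$ of $(kGb,kG'b')$-bimodules is {\it equivariant} if for each $\tau\in\A(G)_b$ there is $\tau'\in\A(G')$, with the same component in $\Aut(k)$, such that ${}^{(\tau,\tau')}X\simeq X$. In checking this we may alter $\tau$ and $\tau'$ by inner automorphisms.

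\begin{lemma}\label{transfer}
Let $b$ and $b'$ have abelian defect groups. If $b'$ is good and there is an equivariant permutation Rickard complex $X$ for $kGb$ and $kG'b'$, then $b$ is good. Every block with a normal abelian defect group is good.
\end{lemma}

\begin{proof}
Let $X'$ be an invariant complex for $b'$, and choose $M$ such that $X\otimes X'\otimes M$ is normalised. Given $\tau\in\A(G)_{(P,e)}$, we may choose $\tau'$ fixing $(P',e')$. Then $(\tau,\tau')$ fixes $X\otimes X'$. By uniqueness $(\tau',\tau)$ fixes $M$, so $X\otimes X'\otimes M$ is invariant. For the last assertion use the Morita bimodule $kGe$.
\end{proof}

\begin{proposition}\label{descent}
Let $\kappa$ be the residue field of $\O$, and embed $k$ in an algebraic closure of $\kappa$. Let $\beta$ be a block of $\O G$, and let $b$ be a block of $kG$ that is a summand of the image of $\beta$. If $b$ is good, then $\O G\beta$ is splendidly Rickard equivalent to its Brauer correspondent.
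\end{proposition}

\begin{proof}
By Proposition \ref{normalise} there is a minimal splendid invariant complex $X$ for $b$. Then $X'=X\otimes_{kH}ekN_G(P)$ is a minimal splendid Rickard complex for $b$ and its Brauer correspondent.

Let $k_0$ be the finite field generated by the coefficients of $b$, and let $\sigma(x)=x^{|k_0|}$. After composition with conjugation by an element of $N_G(P)$, the automorphism $\sigma$ fixes $(P,e)$. Hence ${}^\sigma X'\cong X'$. In other words, $X'$ has a $\sigma$-semilinear chain automorphism commuting with $G\times N_G(P)$. By Lang's theorem, its fixed points form a complex $X_0$ over $k_0$ with $k\otimes_{k_0}X_0\cong X'$.

By \cite[Proposition 4.5, Lemmas 5.1 and 5.2]{KL}, $X_0$ is a splendid Rickard complex. Extend scalars to $\kappa k_0$, restrict them to $\kappa$ \cite[Theorem 6.5]{KL}, and lift to $\O$ by \cite[Theorem 5.2]{Ric} (see \cite[Theorem 2.1]{HLZ}).
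\end{proof}

\section{Rickard complexes arising from basic Morita equivalences}

A Morita bimodule $M$ for $kGb$ and $kG'b'$ is {\it basic} if it has an endopermutation source $V$. We use the following results of Puig (\cite[\S7]{P99}, \cite[\S9.11]{Lin}). Basic bimodules are closed under duals and tensor products. One can identify defect groups of $b$ and $b'$ with one group $P$, and choose source idempotents $i$ and $j$, in such a way that $\Delta P$ is a vertex of $M$, the two fusion systems agree, $V$ is stable under fusion, and $M$ is a summand of
$$\mathcal W(V):=kGi\otimes_{kP}\Ind_{\Delta P}^{P\times P}(V)\otimes_{kP}jkG' .$$

The passage from $M$ to a Rickard complex is due to Rickard \cite[\S7]{Ric} and Linckelmann \cite{Lin15}. We need to know that it can be made canonical.

\begin{proposition}\label{XM}
To each basic Morita bimodule $M$ between blocks with abelian defect groups one can attach a permutation Rickard complex $X(M)$, well defined up to homotopy, with the following properties.

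\noindent{\rm(1)} $X(M)$ is a summand of a complex induced from a vertex of $M$.

\noindent{\rm(2)} $X({}^{(\tau,\tau')}M)\simeq{}^{(\tau,\tau')}X(M)$. In particular, $X(M)$ is equivariant if $M$ is.

\noindent{\rm(3)} $X(M\otimes M_0)\simeq X(M)\otimes M_0$ for every $p$-permutation Morita bimodule $M_0$.
\end{proposition}

\begin{proof}
By Dade's classification \cite{D78}, the class of $V$ in the Dade group is uniquely of the form $\sum_{U<P}n_U[\Omega_{P/U}(k)]$, where $n_U\in\{0,1\}$ if $P/U$ is cyclic and $n_U=0$ if $|P/U|=2$. Let $Y_U$ be the augmentation $k(P/U)\to k$, placed in degrees $0$ and $1$. Put $Y=\bigotimes_UY_U^{\otimes n_U}$, using duals for negative exponents.

The homology of $Y$ lies in degree $0$ and has $V$ as a summand. Each $Y_U^*\otimes_kY_U$ is split, since its outer terms are projective for $P/U$. So $Y^*\otimes_kY$ is homotopy equivalent to a module in degree $0$. By the uniqueness of the $n_U$, we have ${}^\varphi Y\cong Y$ for all $\varphi\in E$.

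Put $W=\mathcal W(Y)$. The bimodule $ikGi$ is a sum of modules $\Ind_{\Delta\varphi}^{P\times P}k$, where each $\varphi$ is a restriction of an element of $E$. Hence $W^*\otimes_{kG}W$ is a sum of complexes obtained by applying additive functors to ${}^\varphi Y^*\otimes_kY$. It is therefore homotopy equivalent to its homology in degree $0$, and so is $W\otimes_{kG'}W^*$.

Taking $\Delta G'$-fixed points in $W^*\otimes_{kG}W$ shows that the endomorphism algebra of $W$ in the homotopy category is $\End_{k(G\times G')}(H^0(W))$. So $W$ has a summand $X(M)$ with homology $M$, unique up to homotopy. The complexes $X(M)^*\otimes X(M)$ and $X(M)\otimes X(M)^*$ are split, with homology $M^*\otimes M$ and $M\otimes M^*$. Thus $X(M)$ is a Rickard complex, and (1) holds.

It remains to see that the choices do not matter. Put $\Gamma=G\times G'$. Up to conjugation by $P$-fixed units, $i$ and $j$ are determined by the block $\varepsilon$ of $kC_\Gamma(\Delta P)$ to which they belong. The Green correspondent of $M$ in $N_\Gamma(\Delta P)$ is a summand of the module induced from $kC_\Gamma(\Delta P)\varepsilon\otimes_{k\Delta P}V$. Its restriction to $C_\Gamma(\Delta P)$ therefore determines $(\varepsilon,V)$ up to $N_\Gamma(\Delta P)$-conjugacy. So all choices of $(\Delta P,\varepsilon,V)$ are conjugate in $\Gamma$ and give isomorphic complexes $W$.

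Now (2) follows by transport of structure. For (3), let $M_0$ be a bimodule for $G'$ and $G''$. By the theorem of Puig and Scott \cite[7.5]{P99}, we have $jM_0\cong j''kG''$ as $(kP,kG'')$-bimodules, for a source idempotent $j''$ and a suitable identification of defect groups. So $W\otimes M_0$ is the complex $W$ attached to $M\otimes M_0$.
\end{proof}

A block is {\it inertial} if it is basic Morita equivalent to a block with a normal defect group. Nilpotent blocks are inertial.

\begin{proposition}\label{inertial}
Let $b$ be inertial with abelian defect group $P$. Then there is an invariant permutation Rickard complex for $kGb$ and $kHe$ that is a summand of a complex induced from $\Delta P$. In particular, the conclusion of {\rm(I)} holds for inertial blocks.
\end{proposition}

\begin{proof}
By Propositions \ref{normalise} and \ref{XM} (3), there is a basic bimodule $M$ for $kGb$ and $kHe$ such that a shift $X$ of $X(M)$ is normalised. As $X(\Delta P)\ne0$, the group $\Delta P$ is a vertex of $M$.

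Let $\tau\in\A(G)_{(P,e)}$, and write ${}^\tau M\cong M\otimes M_0$. Then $M_0$ is a basic self-equivalence of $kHe$, with source $V_0$, say. For a simple $kHe$-module $S$, the simple module $M_0\otimes_{kH}S$ is a summand of $\Ind_P^HV_0$. Since $P$ is normal in $H$ and acts trivially on simple modules, $V_0=k$. Hence ${}^\tau X\simeq X\otimes M_0$. Both $X$ and ${}^\tau X$ are normalised, so $M_0\cong kHe$. The last assertion follows from \S\ref{graded}.
\end{proof}

\section{On normal subgroups}

Given a block $b$ of $kG$, we call a subgroup of $G$ {\it admissible} if it is stable under $\A(G)_b$. Admissible subgroups are normal. The first lemma goes back to Koshitani and K\"ulshammer \cite{KK}, and the second uses the method of Dade \cite{D73}.

\begin{lemma}\label{inner}
Let $G=NP$, where $N$ is normal and $P$ is an abelian defect group of $b$. Then every component of the $G/N$-graded algebra $kGb$ contains a central unit. In particular, $P$ acts on $kNb$ by inner automorphisms.
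\end{lemma}

\begin{proof}
The idempotents $b$ and $e$ lie in $kN$. We have $P=[P,H]\times C_P(H)$ and $[P,H]\le N$, so it suffices to treat the component $kNbu$ for $u\in C_P(H)$. Write $e=\Tr_P^H(a)$ with $a\in kCe$. Taking components, we may assume that $a\in kN$. The central element $z=\Tr_P^G(aub)$ lies in $kNbu$, and $\Br_P(z)e=ue$. So $z$ is not nilpotent, and it is a unit of the local ring $Z(kGb)$.
\end{proof}

\begin{lemma}\label{glauberman}
Let $N\le N_1$ be normal subgroups of $G=N_1P$, where $P$ is a $p$-group and $N_1/N$ is a $p'$-group. Let $c$ be a $G$-stable block of $kN$ such that $N_1$ acts on $kNc$ by inner automorphisms. Let $b$ be a $P$-stable block of $kN_1$ covering $c$. Then there is a basic Morita bimodule for $kGb$ and $k(NP)c$ that is fixed by the stabiliser of $(N,N_1,P,b)$ in $\A(G)$.
\end{lemma}

\begin{proof}
The homogeneous units of $kN_1c$ that centralise $kNc$ form a central extension of $N_1/N$ by $k^\times\times(1+J(Z(kNc)))$. The second factor has $p$-power exponent, so it has a unique complement. This complement spans a twisted group algebra $\mathcal T$ of $N_1/N$, and $kN_1c=\mathcal T\otimes_kkNc$.

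Hence $b\in\mathcal T$ and $\mathcal Tb=\End_k(V)$ for some $V$. The action of $NP/N$ on $\mathcal Tb$ lifts to a unique homomorphism $s:NP/N\to(\mathcal Tb)^\times$. Since $\mathcal T$ has a $P$-stable basis, $V$ is an endopermutation module.

The map $g\mapsto s(g)^{-1}gb$ identifies $k(NP)c$ with the centraliser of $\mathcal Tb$ in $kGb$. So $kGb\cong\End_k(V)\otimes_kk(NP)c$, and $M=V\otimes_kk(NP)c$ is a Morita bimodule. Its restriction to the subgroup $NP\times NP$, which has $p'$-index, is a summand of $\Ind_{\Delta NP}^{NP\times NP}V$. So $M$ is basic. All these constructions are canonical, whence the last assertion.
\end{proof}

\begin{proposition}\label{coprime}
Let $G_0$ be an admissible subgroup of $p'$-index, and suppose that $b$ covers a $G$-stable good block $b_0$ of $kG_0$. Then $b$ is good.
\end{proposition}

\begin{proof}
Let $P,e_0,C_0,H_0$ be the local data of $b_0$. Put $\tilde H=N_G(P,e_0)$, so that $G=G_0\tilde H$. Let $X$ be a minimal normalised invariant complex for $b_0$. It is indecomposable, so $\Aut(X)=k^\times\times(1+J)$, where $J$ is the radical of its algebra of chain endomorphisms.

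Let $\mathcal G$ be the group of pairs $(h,f)$, where $h\in\tilde H$ and $f$ is a $k$-linear chain automorphism of $X$ satisfying $f(axa')={}^ha\,f(x)\,{}^ha'$. By invariance, $\mathcal G$ maps onto $\tilde H$. The action of $\Delta H_0$ embeds $H_0$ as a normal subgroup of $\mathcal G$.

On $H^0(e_0X(\Delta P))\cong kC_0e_0$, the pair $(h,f)$ acts as $x\mapsto z\,{}^hx$, for a unit $z$ of the local ring $Z(kC_0e_0)$. Let $\chi(h,f)\in k^\times$ be the residue of $z$. It does not depend on the bimodule isomorphism with $kC_0e_0$. The map $\chi$ is a homomorphism, and it is the identity on scalars. It is trivial on $H_0$ because $X$ is normalised.

Thus $\ker(\chi)/H_0$ is an extension of the $p'$-group $\tilde H/H_0$ by $1+J$. The group $1+J$ has a finite filtration by $k$-vector spaces. So the extension splits, and all splittings are conjugate. This means that $X$ extends to a complex $X^1$ for $(G_0\times H_0)\Delta\tilde H$ on which $\chi$ is trivial, and that $X^1$ is unique up to isomorphism. By uniqueness, $X^1$ is fixed by the stabiliser of $(P,e_0)$ in $\A(G)_b$.

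Being a $p$-permutation module and being a homotopy equivalence are both detected on subgroups of $p'$-index. So by \S\ref{graded}, $\Ind X^1$ is a permutation Rickard complex for $kGb_0$ and $k\tilde He_0$. It gives an equivariant one for $b$ and some block of $k\tilde H$. That block has the normal defect group $P$, and Lemma \ref{transfer} applies.
\end{proof}

We also need an equivariant form of the K\"ulshammer--Puig theorem.

\begin{proposition}\label{KP}
Let $N$ be admissible, and suppose that $b$ covers a $G$-stable nilpotent block $c$ of $kN$ with abelian defect group $Q$. Then there are an extension $\Lambda$ of $G/N$ by $Q$, a central extension $G'$ of $\Lambda$ by a finite $p'$-group, a block $b'$ of $kG'$, and an equivariant basic Morita bimodule for $kGb$ and $kG'b'$.
\end{proposition}

\begin{proof}
Let $S_\gamma$ be a defect pointed group of $G_{\{c\}}$ on $kN$ with $S\cap N=Q$. Take $i\in\gamma$ and put $A=ikGi$. By \cite{KP} (see \cite[\S9]{CMT} for the grading), there is an isomorphism of $G/N$-graded interior $S$-algebras
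$$A\cong\End_k(V)\otimes_kB,\qquad B=k_\alpha\Lambda .$$
Here $\Lambda/Q\cong G/N$, the group $S$ is a Sylow $p$-subgroup of $\Lambda$, and $V$ is an indecomposable endopermutation $kS$-module with vertex $S$. The Morita bimodule $M=kGi\otimes_A(V\otimes B)$ is a summand of $kGi\otimes_{kS}(V\otimes B)$, so its block components are basic.

Let $\hat\Lambda=k^\times\Lambda\le B^\times$. The transfer $x\mapsto x^{|\Lambda|}$ is a homomorphism $\hat\Lambda\to k^\times$. Its kernel $G'$ is a finite characteristic subgroup with $\hat\Lambda=k^\times G'$. So $B$ is a direct factor of $kG'$. Let $b'$ be the block that corresponds to $b$ under $M$.

Let $\tau\in\A(G)_b$. We may assume that $\tau$ fixes $S_\gamma$. Composing it with conjugation by a unit of $(kN)^S$ gives a semilinear automorphism $\theta$ of $A$ that preserves $S$ and permutes the components. The subalgebra $\End_k(V)\otimes kS$ is $\theta$-stable, and its unique simple module restricts to $V$. So $V^*$ has a semilinear bijection compatible with $\theta|_S$. With it we extend $\theta$ to
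$$\End_k(V^*)\otimes A\cong\End_k(V^*\otimes V)\otimes B .$$

The permutation module $V^*\otimes V$ has exactly one trivial summand. Let $\epsilon$ be a projection onto it. The identity component of the displayed algebra has Brauer quotient $kC_Q(S)$, so $S$ has only one local point on that component, and $\epsilon\otimes1$ belongs to it. After conjugation by an $S$-fixed unit of that component, $\theta$ fixes $\epsilon\otimes1$. It then induces an automorphism $\theta'$ of the corner algebra, which is $B$. The Morita equivalence between $A$ and this corner is given by $V\otimes B$. Hence $(\tau,\theta')$ fixes $M$.

The automorphism $\theta'$ preserves $S$, $Q$ and the group $\mathcal U=(kQ)^\times\hat\Lambda$ of homogeneous units. In $\mathcal U/k^\times Q$, the normal subgroup $W=(kQ)^\times/k^\times Q$ is abelian of $p$-power exponent. The images of $\hat\Lambda$ and $\theta'(\hat\Lambda)$ are complements to $W$ that share the Sylow $p$-subgroup $S/Q$. The restriction $H^1(G/N,W)\to H^1(S/Q,W)$ is injective, so these complements are conjugate. After an inner automorphism of $B$, therefore, $\theta'$ preserves $\hat\Lambda$, and hence $G'$. It then comes from an element of $\A(G')$.
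\end{proof}

\section{Proof of Theorem \ref{reduction}}\label{s:red}

Let $(G,b)$ be a counterexample with $|G:Z_0|$ minimal, where $Z_0=O_{p'}(Z(G))$.

\medskip\noindent{\it Step 1. The block $b$ covers a unique block of each admissible subgroup.}
Otherwise, let $G'<G$ be the stabiliser of a covered block, and let $b'$ be the Fong--Reynolds correspondent of $b$ in $G'$. It is good by minimality. The Morita bimodule $kGb'$ is equivariant, since the covered blocks are $G$-conjugate. This contradicts Lemma \ref{transfer}.

\medskip\noindent{\it Step 2. The generalised Fitting subgroup is $N=Z_0O_p(G)L_1\cdots L_t$, and the covered block $b_i$ of each component $L_i$ is not nilpotent.}
Suppose that $b$ covers a nilpotent block, with defect group $Q$, of an admissible subgroup $N'\ge Z_0$. Propositions \ref{KP} and \ref{XM}, Lemma \ref{transfer} and minimality give $|G:N'||Q|\ge|G:Z_0|$. So $N'=Z_0\times Q$. Apply this to $O_{p'}(G)$, and to the product of $Z_0$ with those components whose covered blocks are nilpotent.

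\medskip\noindent{\it Step 3. Reduction to $NP$.}
Let $c$ be the block of $kN$ covered by $b$. It is a block of $k(NP)$ with defect group $P$. The defect group $Q_i=P\cap L_i$ of $b_i$ is not central in $L_i$, so $C_G(P)$ normalises $L_i$.

Let $G^\circ$ be the admissible subgroup of elements that centralise $O_p(G)$ and normalise every $L_i$. It contains $NC_G(P)$. So $b$ is the only block covering its block of $kG^\circ$, and $|G:G^\circ|$ is prime to $p$ \cite[\S15, Theorem 1]{Alp}. By Proposition \ref{coprime} and minimality, $G=G^\circ$. Thus $G/N$ embeds in $\prod_i\Out(L_i)$ and is solvable.

By Step 1, $P$ covers each $p$-factor of the upper $p$-series of $G/N$. So $PN/N$ is an abelian Sylow $p$-subgroup of $G/N$, and $G/N$ has $p$-length at most $1$. By Proposition \ref{coprime} again, $G/N=O^{p'}(G/N)$. Therefore $G=N_1P$, where $N_1/N=O_{p'}(G/N)$, and $G$ is generated by $N$ and the conjugates of $P$.

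By Lemma \ref{inner}, $G$ acts on $kNc$ by inner automorphisms. By Lemma \ref{glauberman}, Proposition \ref{XM} and Lemma \ref{transfer}, we reach a contradiction once we show that $c$ is a good block of $k(NP)$. So we now replace $(G,b)$ by $(NP,c)$.

\medskip\noindent{\it Step 4. Construction of the complex.}
We have $G=LP$, where $L=Z_0L_1\cdots L_t$, and $P\cap L=Q_1\cdots Q_t$. Also $b=b_0b_1\cdots b_t$ for a block $b_0$ of $kZ_0$. Each $b_i$ with $i\geq 1$ is a block of $G_i=L_iP$ with defect group $P$. Choose maximal $b_i$-Brauer pairs $(P,e_i)$, and put $K_i=N_{L_i}(P,e_i)$. Then $e_i\in kK_i$.

Let $\mathcal B\le\A(G)_b$ be the subgroup of elements that fix $P$ and permute the pairs $(L_i,e_i)$. Conjugating first in $G$ and then in the groups $N_{L_i}(P)$ shows that $\A(G)_b$ is generated by $\mathcal B$ and inner automorphisms.

By (I), each $b_i$ has an invariant complex $X_i=\Ind X_i^1$, where $X_i^1$ is a minimal complex for $\Omega_i=(L_i\times K_i)\Delta P$. By \S\ref{graded} we may take $X_i$ normalised. By Proposition \ref{normalise} (2) we may assume that $\Delta C_P(L_i)$ acts trivially on it.

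The group $G_i\times K_iP$ is the product of $\Omega_i$ and the central subgroup $1\times C_P(K_i)$. So $X_i$ restricts to a multiple of $X_i^1$, and $X_i^1$ is invariant too. We choose $X^1_i$ for one index in each $\mathcal B$-orbit and transport it to the others. Then $\mathcal B$ permutes the $X_i^1$ up to isomorphism.

Put $\tilde L=Z_0\times\prod_iL_i$ and $\tilde K=Z_0\times\prod_iK_i$. Let $P$ act diagonally on
$$\tilde X=kZ_0b_0\otimes_kX_1^1\otimes_k\cdots\otimes_kX_t^1 .$$
This is a complex of $p$-permutation modules for $(\tilde L\times\tilde K)\rtimes P$. Its action maps \eqref{action} are tensor products of those of its factors, so they are $P$-equivariant homotopy equivalences.

Let $Z_1$ be the kernel of $\tilde L\to L$. It is central and acts in the same way on both sides of $\tilde X$. Put $X^1=k\otimes_{kZ_1}\tilde X$, $K=\tilde K/Z_1$ and $f=b_0e_1\cdots e_t$. The action maps of $X^1$ are obtained by applying $k\otimes_{kZ_1}-$, so they remain equivariant homotopy equivalences.

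An element $u\in Q_i\le P$ acts on $X_i^1$ as $(u,u)\in L_i\times K_i$. It acts trivially on $X_j^1$ for $j\ne i$, because $u\in C_P(L_j)$. So $X^1$ is a complex of $p$-permutation modules for $(L\times K)\Delta P$.

By \S\ref{graded}, $\Ind X^1$ is a permutation Rickard complex for $kGb$ and $k(KP)f$. It is fixed by $\mathcal B$, so it is equivariant. In particular $f$ is a block. Its defect groups have order $|P|$ by \eqref{brauer}, so its defect group is the normal subgroup $P$. By Lemma \ref{transfer}, $b$ is good. \hfill$\square$

\section{Rickard equivalences in $\PSL(2,q)$}\label{s:psl}

We first give an invariance criterion for the construction of Rouquier and Okuyama. We write $\mathsf P(U)$ for a projective cover of $U$.

Let $A_0,\dots,A_r=B$ be indecomposable non-simple symmetric $k$-algebras. Let $M_t$ be an $(A_t,B)$-bimodule without projective summands that induces a stable equivalence of Morita type, with $M_r=B$. For $t<r$, let $N_t=(N_t^{-1}\to N_t^0)$ be a Rickard complex for $A_t$ and $A_{t+1}$. We assume that $N_t^{-1}$ is a projective bimodule, and that $N_t^0\otimes M_{t+1}\cong M_t$ up to projective summands. We also assume that, in the homotopy category of left $A_t$-modules, $N_t$ has the same indecomposable summands as a tilting complex
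\begin{equation}\label{tilt}
\bigoplus_{S\in I_t}\mathsf P(M_t\otimes_BS)\otimes_k\mathsf P(S)^*\longrightarrow M_t ,
\end{equation}
where $I_t$ is a set of simple $B$-modules.

\begin{lemma}\label{okuyama}
Let $\tau_0$ and $\tau$ be automorphisms of the rings $A_0$ and $B$, semilinear for the same $\sigma\in\Aut(k)$. Suppose that $(\tau_0,\tau)$ fixes $M_0$ and that $\tau$ stabilises each $I_t$. Then $(\tau_0,\tau)$ fixes $X=N_0\otimes_{A_1}\cdots\otimes_{A_{r-1}}N_{r-1}$ up to homotopy.
\end{lemma}

\begin{proof}
We allow bimodules on which the two actions of $k$ differ by $\sigma$. Let $\Phi_0$ and $\Phi$ be the invertible bimodules defined by $\tau_0$ and $\tau$. Suppose that $\Phi_t$ is an invertible $(A_t,A_t)$-bimodule with $\Phi_t\otimes M_t\cong M_t\otimes\Phi$.

The functor $\Phi_t\otimes-$ fixes both terms of \eqref{tilt} as left modules. A two-term tilting complex is determined by its terms \cite[Theorem 5.5]{AIR}, so this functor fixes \eqref{tilt}. Consequently $N_t^*\otimes\Phi_t\otimes N_t$ is quasi-isomorphic to an invertible bimodule $\Phi_{t+1}$. Thus $\Phi_t\otimes N_t\cong N_t\otimes\Phi_{t+1}$ in the derived category. Passing to the stable category gives $\Phi_{t+1}\otimes M_{t+1}\cong M_{t+1}\otimes\Phi$. This is an isomorphism of bimodules, as neither side has a projective summand.

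By induction $\Phi_r\cong\Phi$, and $\Phi_0\otimes X\cong X\otimes\Phi$ in the derived category. Both complexes have projective, hence injective, terms outside degree $0$. Between such complexes, morphisms in the homotopy category and in the derived category coincide.
\end{proof}

\begin{proposition}\label{psl}
Let $T=\PSL(2,q)$ be simple of order divisible by $p$. If $p$ is odd or $q$ is even, then $T$ satisfies {\rm(I)}.
\end{proposition}

\begin{proof}
Let $G=LP$ and $b$ be as in (I), and put $Q=P\cap L$. If $Q$ is central in $L$, then $b$ is nilpotent and Proposition \ref{inertial} applies. Otherwise $Q$ is a Sylow $p$-subgroup of $L$, because the Sylow $p$-subgroups of $L/O_p(L)$ intersect trivially. As $Q$ is abelian and $L$ is perfect, transfer gives $O_p(L)=1$.

A Sylow $p$-subgroup of $\Aut(T)$ is an extension of $Q$ by a cyclic group of field automorphisms. This cyclic group acts faithfully on $Q$: if it is non-trivial, then $|\PSL(2,q^{1/p})|_p<|Q|$. Hence $P$ induces inner automorphisms, and $G=L\times C_P(L)$. It suffices to show that $b$ is a good block of $kL$, since we can then tensor with $kC_P(L)$. So let $G=L$. Let $M_0$ be the non-projective summand of $bkGe$. It is invariant and induces a stable equivalence of Morita type.

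Suppose that $p\mid q$. We may take $G=\SL(2,q)$. The complex of Okuyama \cite{Oku} and Yoshii \cite{Yo} is splendid and has the form considered in Lemma \ref{okuyama}, with $M_t=A_t$; see \cite[Theorem 3.1 and Propositions 5.2, 5.3, 5.6]{HLZ}. The simple $kH$-modules are the characters $a\mapsto a^\lambda$ of $\F_q^\times$, and each $I_t$ is stable under $\lambda\mapsto p\lambda$ \cite[Remark 4.1]{HLZ}. Diagonal automorphisms fix these characters, while field automorphisms and $\Aut(k)$ multiply $\lambda$ by powers of $p$. So the complex is invariant.

Suppose that $p\nmid q$. Then $P$ is cyclic and $|E|\le2$. We may assume that $b$ is not nilpotent, so that its Brauer tree is a line with two edges. If the exceptional vertex is absent or in the middle, then both blocks are serial. In this case a Heller translate of $M_0$ sends simple modules to simple modules, so it is a basic Morita bimodule (see \cite[Chapter 11]{Lin}). Thus $b$ is inertial.

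Otherwise the two simple $kGb$-modules have different Cartan invariants, so $\A(G)_{(P,e)}$ fixes both. It then fixes the tops of their Green correspondents, which are the two simple $kHe$-modules. By \cite{Rou}, some summand $N^{-1}$ of $\mathsf P(M_0)$ gives a Rickard complex $N^{-1}\to M_0$. Lemma \ref{okuyama}, with $r=1$, shows that it is invariant.
\end{proof}

\noindent{\it Proof of Theorem \ref{mainodd} for odd $p$.} By Dickson's theorem, every non-abelian simple section of a group $\PSL(2,q)$ is again such a group. Apply Proposition \ref{psl}, Theorem \ref{reduction} and Proposition \ref{descent}. \hfill$\square$

\section{$2$-blocks of groups of Lie type in odd characteristic}\label{s:lie}

From now on $p=2$. We call a block with abelian defect groups {\it standard} if it is inertial, or basic Morita equivalent to the principal block of $\Alt_5\times R$ for an abelian $2$-group $R$. Blocks with defect groups of order at most $4$ are standard \cite{Lin94}.

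\subsection{Standard blocks}

\begin{lemma}\label{standard}
The conclusion of {\rm(I)} holds whenever $b$ is standard.
\end{lemma}

\begin{proof}
By Proposition \ref{inertial}, we may assume that there is a basic bimodule $M$ for $b$ and the principal block $b'$ of $G'=\Alt_5\times R$. We use its vertex to identify $P$ with $C_2^2\times R$.

We claim that every basic self-equivalence $M_0$ of $kG'b'$ is induced by an automorphism of $G'$. Fusion-preserving automorphisms of $P$ extend to $G'$, so we may assume that $M_0$ has vertex $\Delta P$. Let $V$ be its source. The simple module $M_0\otimes_{kG'}k$ is a summand of $\Ind_P^{G'}V$.

The two non-trivial simple modules of $b'$ have vertex $P$ and sources of dimension $2$, whereas $\dim V$ is odd. So $M_0\otimes_{kG'}k=k$, and $V=k$. Thus $M_0$ is the Scott module with vertex $\Delta P$, which is $kG'b'$. This proves the claim. As $\Aut(k)$ fixes $b'$, it follows that $M$ is equivariant.

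We have $C_2^2=[P,E]\le L$, so the map $P\to G/L$ extends to $G'$. For these maps $X(M)$ is graded. So is $X'\otimes_kkR$, where $X'$ is the invariant complex for $\Alt_5=\SL(2,4)$ given by Proposition \ref{psl}. By \S\ref{graded}, the proof of Lemma \ref{transfer} produces a graded invariant complex for $b$.
\end{proof}

The next lemma is an instance of Puig's theory of central extensions \cite{P01}.

\begin{lemma}\label{central}
Let $P$ be abelian and $Z\le P\cap Z(G)$. If the image $\bar b$ of $b$ in $k(G/Z)$ is standard, then so is $b$.
\end{lemma}

\begin{proof}
Write $P=[P,E]\times R$ with $R=C_P(E)\ge Z$. There is a basic bimodule $\bar M$ for $\bar b$ and a block of $G''\times R/Z$. Here $G''$ is $\Alt_5$ or $[P,E]\rtimes\tilde E$, where $\tilde E$ is a central extension of $E$ of odd order. Put $G'=G''\times R$, let $V$ be the inflation to $P$ of a source of $\bar M$, and let $W=\mathcal W(V)$. Then $W$ is free over $kZ$, and $\bar M$ is a summand of $\bar W=k\otimes_{kZ}W$.

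We have $\End(W)=\Hom_{k\Delta P}(V,iWj)$. The $k(P\times P)$-module $iWj$ is a sum of modules induced from $\{(x,y)\mid xy^{-1}\in[P,E]\}$. This subgroup contains $\Delta P$ and meets $Z\times1$ trivially. So the restriction of $iWj$ to $(Z\times1)\Delta P$ is induced from $\Delta P$. It follows that $\End(W)\to\End(\bar W)$ is surjective.

Hence $\bar M$ lifts to a summand $M$ of $W$. The two action maps of $M$ are maps of free $kZ$-modules that become isomorphisms modulo $J(kZ)$. So $M$ is a basic Morita bimodule.
\end{proof}

\subsection{Jordan decomposition}

Algebraic groups are defined over a field of odd order $q$, with Frobenius endomorphism $F$.

\begin{lemma}\label{BDR}
Let $\bH$ be connected reductive, and let $s\in\bH^{*F}$ be semisimple of odd order. Let $\bM$ be an $F$-stable Levi subgroup with $C_{\bH^*}(s)\le\bM^*$. Let $M$ be the Bonnaf\'e--Rouquier Morita bimodule between the sums of the blocks of $k\bH^F$ and $k\bM^F$ labelled by $s$. Then $M^*\otimes_kM$ is a $2$-permutation module, and $M$ is relatively $\Delta\bM^F$-projective. In particular, its block components are basic.
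\end{lemma}

\begin{proof}
The module $M$ is the homology of a complex $Y$ of relatively $\Delta\bM^F$-projective $2$-permutation modules. Each Brauer construction of $Y$ has homology in at most one degree. This is shown in \cite[\S7]{BDR}, in the course of proving that $Y$ is a Rickard complex. So all Brauer constructions of $Y^*\otimes_kY$ have homology in degree $0$ only. By \cite[Lemma A.3]{BDR}, $Y^*\otimes_kY\simeq M^*\otimes_kM$. Finally, $M$ is a summand of $M\otimes_kM^*\otimes_kM$.
\end{proof}

We also use the following list. Let $\bH$ be simple and simply connected. Let $c$ be an isolated $2$-block of $\bH^F$ whose defect groups are abelian modulo $Z(\bH^F)$. Then one of the following holds.

\smallskip
(a) $\bH$ has type $G_2$, $F_4$, $E_6$ or $E_8$, and $c$ has defect zero.

(b) $\bH^F=\SL(2,q)$ with $q\equiv\pm3\pmod 8$, and $c$ is principal.

(c) $\bH$ has type $E_7$ and $q\equiv\pm3\pmod8$. The defect groups of $c$, and those of the corresponding block of the adjoint group, are non-abelian of order $8$.

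\smallskip\noindent
This is the isolated case of \cite[Lemma 5.2]{EKKS} and its proof. In type $A$ an isolated block is principal. The blocks in type $E_7$ are the non-principal unipotent ones. For both isogeny types, their defect groups have order $(q^2-1)_2$ and contain an inverted cyclic subgroup of index $2$ \cite{En}.

\begin{proposition}\label{lie}
Let $G=LP$ and $b$ be as in {\rm(I)}, with $C_P(L)=1$. Suppose that $L=\bG^F/O_2(Z(\bG^F))$, where $\bG$ is simple and simply connected. Then $b$ is standard.
\end{proposition}

\begin{proof}
Choose a regular embedding $\bG\le\tG$. In type $A$ take $\tG=\GL_n$. In type $E_6$ take the usual embedding with centre of dimension $1$, to which the graph and field automorphisms extend.

Let $b_1$ be the block of $k\bG^F$ dominating $b$. Let $\tilde b$ be a block of $k\tG^F$ covering $b_1$, with semisimple label $s$. Any two choices of $\tilde b$ differ by a linear character. Let $\bM$ be dual to the smallest Levi subgroup containing the connected group $C_{\tG^*}(s)$.

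By Lemma \ref{BDR}, $\tilde b$ is basic Morita equivalent to an isolated block $\tilde c$ of $k\bM^F$, and they have a common defect group $\tilde D$. After conjugation, $D=\tilde D\cap\bG^F$ is a defect group of $b_1$. Thus $[D,D]\le Z(\bG)$.

The group $[\bM,\bM]^F$ is a direct product of groups $H_j$, one for each $F$-orbit of simple factors. Each $D\cap H_j$ is a defect group of an isolated block of $H_j$ covered by $\tilde c$. So each $H_j$ is as in (a), (b) or (c), with $q$ replaced by $q^m$, where $m$ is the length of the orbit. In (b) and (c), the central involution of $H_j$ lies in $[D,D]$, and hence in $Z(\bG)$.

\medskip\noindent{\it Case 1. Every $H_j$ is as in {\rm(a)}.}
Then $\tilde D\cap[\bM,\bM]^F=1$, so the focal subgroup of $\tilde c$ is trivial. Hence $\tilde c$ and $\tilde b$ are nilpotent. We show that $b$ is inertial; compare \cite[Lemma 3.7]{ZZ} and \cite[Theorem 1.1]{JZZ}. Outside types $A$ and $E_6$, the subgroup $\bG^FZ(\tG^F)$ has $2$-power index in $\tG^F$, so $b$ is nilpotent.

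In types $A$ and $E_6$, extend $\tG^F$ by the graph and field automorphisms, and factor out $O_2(Z(\tG^F))$. The resulting group maps onto $\Aut(T)$ with kernel of odd order, so it contains a copy of $G$. In it, $P$ normalises the image $\hat L$ of $O^2(\tG^F)$, and $\hat L/L$ is abelian of odd order. The blocks of $k\hat L$ covering $b$ are nilpotent. They remain so when we replace $\hat L$ by the stabiliser of $b$, which we do.

These blocks form one orbit under the linear characters of $\hat L/L$, so their number is odd and one of them, say $\hat b$, is $P$-stable. It is a nilpotent block of $k(\hat LP)$. Put $L_1=L[\hat L,P]$. Then $L_1P$ is the normal closure of $G$ in $\hat LP$, so it acts on $kLb$ by inner automorphisms, by Lemma \ref{inner}.

The block $\hat b$ covers an odd number of blocks of $kL_1$, so it covers a $P$-stable one, say $b_2$. As a block of $k(L_1P)$, $b_2$ is covered by a nilpotent block. It is therefore inertial, by \cite[Theorem 3.13]{P11}. By Lemma \ref{glauberman}, $b$ is inertial.

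\medskip\noindent{\it Case 2. Some $H_j$ is as in {\rm(c)}.}
As $Z(\bG)\ne1$, the group $\bG$ has type $E_7$. Since $q$ is not a square, the Sylow $2$-subgroup of $\Out(T)$ is generated by the diagonal automorphism. By (c) we have $G=L$ and $|P|=4$.

\medskip\noindent{\it Case 3. Some $H_j=\SL(2,q^m)$ is as in {\rm(b)}.}
Since $q^m\equiv\pm3\pmod8$, the integer $m$ is odd and $q$ is not a square. So $P$ induces only products of inner, diagonal and graph automorphisms.

Choose simple roots for which $\bM$ is standard. The central involution of $H_j$ is $z=\prod_{\alpha\in J}\alpha^\vee(-1)$, where $J$ is the set of the $m$ simple roots of the orbit. As $\bG$ is simply connected, $z$ determines $J$. We inspect the central involutions of $\bG$, using Bourbaki's numbering. In type $A$ we get $A_{2m-1}$ with $J=\{1,3,\dots,2m-1\}$. In each of the types $B$, $C$ and $E_7$ there is only one central involution. In type $D$, since $m$ is odd, we get $D_{2m}$ with $J=\{1,3,\dots,2m-3,i\}$ and $i\in\{2m-1,2m\}$. No other type has a central involution.

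In no case is there room for a second factor as in (b), or for a factor as in (a). So $[\bM,\bM]$ has type $A_1^m$, the element $s$ is central in $\bM^*$, and $[D,D]=\langle z\rangle$.

Suppose first that $\bG^F=\SL^\epsilon(2m,q)$, where $\epsilon=\pm1$. Then $\tilde D$ is a Sylow $2$-subgroup of $\bM^F=\GL^\epsilon(2,q^m)$. As $m$ is odd, $D$ is quaternion of order $8$, and $\tilde D/O_2(Z(\tG^F))$ is dihedral of order $8$.

The element $s$ has $m$ distinct eigenvalues $\lambda^{(\epsilon q)^i}$, where $\lambda$ has odd order. Suppose that an element of $P$ involves the graph automorphism, so that $m>1$. Then $s^{-1}$ is conjugate to $\zeta s$ for a scalar $\zeta$ in the group $\mu$ of $(q-\epsilon)$-th roots of unity. Hence $\lambda^{-1}\equiv\lambda^{(\epsilon q)^i}$ modulo $\mu$, for some $i$. Iterating $m$ times gives $\lambda^{-1}\equiv\lambda$. So $\lambda\in\mu$ and $m=1$, a contradiction.

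The group of outer diagonal automorphisms has $2$-part of order $2$. If $G\ne L$, then $P$ would therefore be the dihedral group above. So $G=L$ and $|P|=4$.

Now suppose that $\bG$ has type $B$, $C$, $D$ or $E_7$, so that $L=T$. Since $P$ stabilises $b_1$, it fixes $z$. The graph automorphism of $D_{2m}$ does not fix $z$. Thus $G$ lies in the adjoint group $\bar G=(\tG/Z(\tG))^F$, and $\bar G/L$ is an abelian $2$-group.

Let $\bar b$ be the block of $k\bar G$ covering $b$, and take $\tilde b$ to dominate it. Put $\bar K=(\bM/Z(\tG))^F$ and $K=G\cap\bar K$. Lemma \ref{BDR}, followed by a twist with a linear character, gives a Morita bimodule $M$ for $\bar b$ and the principal block of $k\bar K$. By \S\ref{graded} it is graded by $\bar G/G\cong\bar K/K$. Its identity component is a Morita bimodule for $kGb$ and the principal block of $kK$ \cite[Theorem 3.4]{Mar}. This component is basic, because $M^*\otimes_kM$ is a $2$-permutation module.

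In particular, $K$ has abelian Sylow $2$-subgroups. The image $K_1\cong\PSL(2,q^m)$ of $H_j$ is normal in $K$, with abelian quotient. The group $K$ acts on $K_1$ through $\PGL(2,q^m)$, whose Sylow $2$-subgroups are non-abelian. So it acts by inner automorphisms, and $K=K_1\times K_0$ with $K_0$ abelian. The principal block of $kK_1$ has defect group $C_2^2$. Hence $b$ is standard.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:two}

By Theorem \ref{reduction} and Proposition \ref{descent}, it suffices to prove the following. This also settles the case $p=2$ of Theorem \ref{mainodd}.

\begin{proposition}
For $p=2$, every non-abelian finite simple group $T$ satisfies {\rm(I)}.
\end{proposition}

\begin{proof}
Let $G=LP$ and $b$ be as in (I), and put $Q=P\cap L$. By Lemma \ref{standard} we may assume that $b$ is not standard. In particular, $Q$ is neither cyclic nor central in $L$.

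\medskip\noindent{\it Characteristic $2$.}
Let $T$ be the Tits group, or of Lie type in characteristic $2$. (We count $\Alt_6$ and ${\rm PSU}(3,3)$ as groups in characteristic $3$.) Every block of $kL$ has central or full defect. So $T$ has abelian Sylow $2$-subgroups, and $T=\SL(2,2^n)$. Proposition \ref{psl} applies.

\medskip\noindent{\it The groups $J_1$, ${\rm Co}_3$ and ${}^2G_2(q)$ with $q>3$.}
These have trivial multiplier and outer automorphism group of odd order. So $G=L\times C_P(L)$, and it suffices to show that $b$ is a good block of $kL$. As $|Q|>4$, the block is principal for $J_1$ and ${}^2G_2(q)$. For ${\rm Co}_3$ it is the unique block with defect group $C_2^3$.

For $J_1$, Craven and Rouquier \cite[\S6.2.3]{CR} construct a splendid equivalence over $\F_2$. It is invariant because $\Out(J_1)=1$.

Put $G'=\SL(2,8)\rtimes C_3$. The blocks of $G'$ and of $G'\times\mathfrak S_3$ are good, by Theorem \ref{reduction} and Proposition \ref{psl}. For ${\rm Co}_3$, the Green correspondent of $kLb$ in $L\times(G'\times\mathfrak S_3)$ is a $2$-permutation Morita bimodule \cite[Theorem 1.5]{KMN}. It is equivariant, since $\Out({\rm Co}_3)=1$ and the Green correspondence commutes with $\Aut(k)$. Lemma \ref{transfer} applies.

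For ${}^2G_2(q)$ there is a $2$-permutation Morita bimodule $M$ for $b$ and the principal block $b'$ of $kG'$. This is due to Landrock--Michler and Okuyama; see \cite[Theorem 1.6]{KMN}. The simple $kG'b'$-modules have dimensions $1,1,1,6,12$. The last two restrict to $C_2^3$ as sums of faithful indecomposable modules of dimension $2$ or $4$, so they are not $2$-permutation modules. Hence $M^*\otimes_{kL}k$ has dimension $1$. After a twist we may assume that it is trivial.

Let $\tau\in\A(L)$ have field component $\sigma$. The self-equivalence $M_0=M^*\otimes_{kL}{}^{(\tau,\sigma)}M$ has trivial source and fixes the trivial module. It has vertex $\Delta C_2^3$, because the inertial quotient $C_7\rtimes C_3$ is self-normalising in $\GL(3,2)$. So $M_0$ is the Scott module $kG'b'$. Thus $M$ is equivariant, and $b$ is good.

\medskip
For all other $T$ we derive a contradiction. By Lemma \ref{central} we may assume that $C_P(L)=1$. Then $Z(L)$ has odd order and $G/Z(L)\le\Aut(T)$. Central subgroups of odd order that act trivially on the block may be added or removed. We use \cite{Atlas} for the individual groups below.

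\medskip\noindent{\it Alternating groups of degree $n\ge7$.}
If $L=\Alt_n$, then $Q$ is a Sylow $2$-subgroup of some $\Alt_{2w}$, so $w=2$. The covering block of $\mathfrak S_n$ has dihedral defect groups of order $8$. Hence $G=L$ and $|P|=4$. For a faithful block of $3.\Alt_7$ we also have $G=L$, because the outer automorphism inverts the centre, and again $|P|\le4$. In both cases $b$ is standard.

\medskip\noindent{\it The other sporadic groups.}
By \cite{Noe}, we may take $L$ to be $M_{12}$, $J_2$, ${\rm HS}$, ${\rm Ru}$ or ${\rm Fi}_{24}'$. Moreover $Q\cong C_2^2$, and $kLb$ has four ordinary irreducible characters. We have $\Out({\rm Ru})=1$. In the other four cases the outer automorphism interchanges two of these characters, so the covering block of $L.2$ has fewer than eight characters. If $G\ne L$, however, Lemma \ref{inner} gives $\dim Z(kGb)=8$. So $G=L$, and $b$ is standard.

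\medskip\noindent{\it Exceptional multipliers in odd characteristic.}
Here $T$ is $\Alt_6$, ${\rm PSU}(4,3)$, $G_2(3)$ or $\Omega_7(3)$. For an involution $x\in Q$, the abelian group $Q$ is a defect group of a block of $C_L(x)$. In the first three groups, $C_T(x)$ has a self-centralising normal $2$-subgroup and non-abelian Sylow $2$-subgroups. So all blocks of $C_L(x)$ have non-abelian defect groups, which is impossible.

In $\Omega_7(3)$ the same argument excludes one class of involutions. The other two centralisers are $(2^2\times{\rm PSU}(4,2)){:}2$ and $2.{\rm PSU}(4,3).2$. The first has quotient $D_8$ by ${\rm PSU}(4,2)$ and fixes both blocks of that subgroup, so it yields only non-abelian defect groups. The second yields $|Q|\le4$, by the case of ${\rm PSU}(4,3)$. For a faithful block of $3.\Omega_7(3)$ we have $G=L$, since the outer automorphism inverts the centre. So such a block is standard. The non-faithful blocks belong to the next case.

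\medskip\noindent{\it The remaining groups of Lie type in odd characteristic.}
We may take $L$ as in Proposition \ref{lie}, which shows that $b$ is standard. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AIR} T. Adachi, O. Iyama, I. Reiten, $\tau$-tilting theory, Compos. Math. 150 (2014).
\bibitem{Alp} J. L. Alperin, Local Representation Theory, Cambridge Univ. Press, 1986.
\bibitem{BP} R. Boltje, P. Perepelitsky, $p$-permutation equivalences between blocks of group algebras, arXiv:2007.09253.
\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat, R. Rouquier, Derived categories and Deligne--Lusztig varieties II, Ann. of Math. 185 (2017).
\bibitem{Br} M. Brou\'e, Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees, Ast\'erisque 181--182 (1990).
\bibitem{CMT} T. Cocone\c{t}, A. Marcus, C.-C. Todea, Block extensions, local categories, and basic Morita equivalences, Q. J. Math. 71 (2020).
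\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, Atlas of Finite Groups, Clarendon Press, 1985.
\bibitem{CR} D. A. Craven, R. Rouquier, Perverse equivalences and Brou\'e's conjecture, Adv. Math. 248 (2013); arXiv:1010.1378.
\bibitem{D73} E. C. Dade, Block extensions, Illinois J. Math. 17 (1973).
\bibitem{D78} E. C. Dade, Endo-permutation modules over $p$-groups II, Ann. of Math. 108 (1978).
\bibitem{EKKS} C. W. Eaton, R. Kessar, B. K\"ulshammer, B. Sambale, $2$-blocks with abelian defect groups, Adv. Math. 254 (2014).
\bibitem{EL} C. W. Eaton, M. Livesey, Morita equivalence classes of $2$-blocks with abelian defect groups of rank $4$, J. London Math. Soc. (2024).
\bibitem{En} M. Enguehard, Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais, J. Algebra 230 (2000).
\bibitem{HZZ} X. Hu, K. Zhang, Y. Zhou, Hyperfocal subalgebras of hyperfocal abelian Frobenius blocks, arXiv:2602.20613.
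\bibitem{Hu} X. Huang, Descent of equivalences for blocks with Klein four defect groups, arXiv:2106.03809; Descent of splendid Rickard equivalences in alternating groups, arXiv:2111.10922.
\bibitem{HLZ} X. Huang, P. Li, J. Zhang, The strengthened Brou\'e abelian defect group conjecture for ${\rm SL}(2,p^n)$ and ${\rm GL}(2,p^n)$, arXiv:2111.11145.
\bibitem{JZZ} F. Jiang, K. Zhang, Y. Zhou, Blocks with a single automorphism orbit of irreducible Brauer characters, arXiv:2604.09161.
\bibitem{KL} R. Kessar, M. Linckelmann, Descent of equivalences and character bijections, in: Geometric and Topological Aspects of the Representation Theory of Finite Groups, Springer, 2018.
\bibitem{KK} S. Koshitani, B. K\"ulshammer, A splitting theorem for blocks, Osaka J. Math. 33 (1996).
\bibitem{KMN} S. Koshitani, J. M\"uller, F. Noeske, Brou\'e's abelian defect group conjecture holds for the sporadic simple Conway group ${\rm Co}_3$, J. Algebra 348 (2011).
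\bibitem{KP} B. K\"ulshammer, L. Puig, Extensions of nilpotent blocks, Invent. Math. 102 (1990).
\bibitem{Lin94} M. Linckelmann, The source algebras of blocks with a Klein four defect group, J. Algebra 167 (1994).
\bibitem{Lin15} M. Linckelmann, On stable equivalences with endopermutation source, J. Algebra 434 (2015).
\bibitem{Lin} M. Linckelmann, The Block Theory of Finite Group Algebras I, II, Cambridge Univ. Press, 2018.
\bibitem{Mar} A. Marcus, On equivalences between blocks of group algebras: reduction to the simple components, J. Algebra 184 (1996).
\bibitem{Mil} S. K. Miller, On endosplit $p$-permutation resolutions and Brou\'e's conjecture for $p$-solvable groups, arXiv:2408.04094.
\bibitem{Noe} F. Noeske, ADGC for sporadic groups, \url{https://www.math.rwth-aachen.de/~Felix.Noeske/tabular.pdf}.
\bibitem{Oku} T. Okuyama, Derived equivalences in ${\rm SL}(2,q)$, preprint, 2000.
\bibitem{P99} L. Puig, On the Local Structure of Morita and Rickard Equivalences between Brauer Blocks, Birkh\"auser, 1999.
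\bibitem{P01} L. Puig, Source algebras of $p$-central group extensions, J. Algebra 235 (2001).
\bibitem{P11} L. Puig, Nilpotent extensions of blocks, Math. Z. 269 (2011).
\bibitem{Ric} J. Rickard, Splendid equivalences: derived categories and permutation modules, Proc. London Math. Soc. 72 (1996).
\bibitem{Rou} R. Rouquier, From stable equivalences to Rickard equivalences for blocks with cyclic defect, in: Groups '93 Galway/St Andrews, Vol. 2, Cambridge Univ. Press, 1995.
\bibitem{Yo} Y. Yoshii, Brou\'e's conjecture for the nonprincipal block of ${\rm SL}(2,q)$ with full defect, J. Algebra 321 (2009).
\bibitem{ZZ} K. Zhang, Y. Zhou, Inertial $2$-blocks with abelian defect groups, arXiv:2604.09186.
\bibitem{ZhZ} Q. Zhou, K. Zhang, $2$-blocks with abelian defect groups and inertial quotient of prime order, arXiv:2604.09974.
\bibitem{Zh} Y. Zhou, $K$-stable splendid Rickard complexes, arXiv:1403.0661.
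\end{thebibliography}

\end{document}
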